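# Rigidity of Dense Totally Geodesic and Totally Magnetic Submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a closed negatively curved Riemannian manifold is locally symmetric as soon as the unit vectors tangent to proper complete totally geodesic submanifolds of dimension at least two are dense. The metric need only be smooth, and nothing is assumed about the codimension, the pinching, or the curvature of the submanifolds. This settles the Filip–Fisher–Lowe conjecture for families of submanifolds which fill the unit tangent bundle. The result extends to Anosov magnetic systems, where the only further examples come from Kähler forms of complex hyperbolic manifolds.

## 1 Introduction

Let $(M,g)$ be a smooth, closed, connected Riemannian manifold of dimension $n\ge3$, and let $\sigma$ be a closed $2$-form on $M$. Define $Y$ by $g(Yv,w)=\sigma(v,w)$. The unit-speed solutions of $D\dot\gamma/dt=Y\dot\gamma$ form the *magnetic flow* $\varphi^t$ on the unit tangent bundle $UM$, which is the geodesic flow when $\sigma=0$. Other speeds reduce to this one by rescaling $g$ and $\sigma$.

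A submanifold $N$ is *totally magnetic* if the flow is tangent to $UN$. Marshall Reber and Terek [MT, Section 3.1] express this as the vanishing of a dynamical second fundamental form, which here is $\mathrm{II}(v,v)-(Yv)^\perp$. One term is even in $v$ and the other is odd, so

$$N\text{ is totally magnetic}\iff N\text{ is totally geodesic and }Y(TN)\subseteq TN.\tag{1.1}$$

See also [ABM]. By a *leaf* we mean a complete, connected, immersed totally magnetic submanifold of dimension $k$, where $2\le k\le n-1$. We always replace a leaf by its universal cover. Let $\mathcal T\subseteq UM$ be the set of unit vectors tangent to leaves.

Cartan's axiom of $k$-planes, and its dynamical version in [MT], say that if every tangent *$k$-plane* is tangent to a leaf, then $\sigma=0$ and $g$ has constant curvature. We ask what happens when only every *vector* is tangent to a leaf. Locally this gives no rigidity, as rotationally symmetric metrics show. Lin and Schmidt [LS] even found complete metrics which are not locally homogeneous, although each geodesic lies in a totally geodesic hyperbolic plane.

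For closed manifolds the question arises in the work of Filip, Fisher and Lowe [FFL]. They prove that a closed real-analytic negatively curved manifold with infinitely many closed totally geodesic hypersurfaces is hyperbolic. They also conjecture that infinitely many maximal closed totally geodesic submanifolds, in any codimension, force local symmetry [FFL, Section 4.2]; see also [Han]. Their proof first shows that $\mathcal T=UM$ and then identifies the metric.

Two methods are known for this second step. The first uses the frame flow to reach Cartan's axiom. It works when the frame flow is ergodic, hence in odd dimensions other than $7$ [BG] and under pinching [CLMS]. It also works for hypersurfaces if one of them is closed, or if $4\nmid n$ and $n\neq134$ [FFL], and [MT] adapts it to magnetic hypersurfaces. This method can only produce constant curvature, whereas $\mathcal T=UM$ in every locally symmetric space of negative curvature. The second method is hyperbolic rank rigidity [Ham, Con, CNS], which requires planes whose curvature is an extreme value of the sectional curvature of $M$.

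We answer the question in general.

**Theorem A.** *Suppose that the magnetic flow of $(g,\sigma)$ is Anosov. Then exactly one of the following holds.*

1. *The set $\mathcal T$ is closed, nowhere dense, and of Liouville measure zero.*
2. *We have $\mathcal T=UM$, and $g$ is locally symmetric of negative curvature. Moreover, either $\sigma=0$, or $(M,g)$ is complex hyperbolic and $\sigma$ is a constant multiple of the Kähler form.*

A closed totally geodesic submanifold is *maximal* if it is proper and lies in no proper closed totally geodesic submanifold of larger dimension.

**Corollary B.** *Let $\sigma=0$ and let $g$ have negative sectional curvature.*

1. *If the unit tangent bundles of the closed totally geodesic submanifolds of dimension between $2$ and $n-1$ have dense union in $UM$, then $(M,g)$ is locally symmetric and arithmetic.*
2. *If $\mathcal T$ contains a nonempty open subset of a single sphere $U_xM$, then $g$ is locally symmetric.*
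3. *Suppose that $M$ also carries a hyperbolic metric $g_0$. If infinitely many maximal closed totally geodesic submanifolds of $(M,g_0)$, of dimension at least $2$, are homotopic to totally geodesic immersions in $(M,g)$, then $g$ has constant curvature.*

Rigidity statements related to (3), with hypotheses on the curvature of $g$ or of the submanifolds, appear in [CMN, Ji, Lo].

The proof of Theorem A does not go through the list of possible Brin groups. We use the magnetic frame flow of [MT] only to arrange the leaves in a smooth family. By (1.1), the first-order deformations of a leaf in this family satisfy both the ordinary and the magnetic Jacobi equations. The Wronskian of two deformations is therefore a Killing field of the leaf which preserves $\sigma$. These fields make the leaf symmetric, and we obtain the following.

**Theorem C.** *Suppose that the magnetic flow is Anosov and $\mathcal T=UM$. Then either $(M,g)$ is complex hyperbolic and $\sigma$ is a nonzero constant multiple of the Kähler form, or $\sigma=0$ and, after rescaling $g$, every unit vector is tangent to a two-dimensional leaf of constant curvature $-1$.*

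In the second case, $-1$ is not known to be an extreme value of the curvature, and we have no bound on the curvature normal to the leaves. However, the Wronskian now takes values in $\mathfrak{sl}_2(\mathbb R)$, so it defines three smooth $2$-forms. A second parity argument shows that these forms determine the stable and unstable bundles.

**Theorem D.** *Suppose that $\sigma=0$, that the geodesic flow is Anosov, and that every unit vector is tangent to a two-dimensional leaf of constant curvature $-1$. Then the stable and unstable bundles are $C^\infty$.*

The theorems of Benoist–Foulon–Labourie [BFL] and Besson–Courtois–Gallot [BCG] then finish the proof. We stress that density is a hypothesis in Corollary B(1). We do not claim that it follows from maximality in variable curvature.

**Organization of the paper.** Section 2 collects the facts we need about Anosov magnetic flows, leaves and Brin groups. In Section 3 we construct smooth families of leaves and prove Theorem C. Section 4 contains the proof of Theorem D, followed by those of Theorem A and Corollary B.

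## 2 Preliminaries

From now on $\varphi^t$ is Anosov, with generator $X$ and splitting $TUM=\mathbb E^s\oplus\mathbb RX\oplus\mathbb E^u$. Passing to a double cover, we assume that $M$ is oriented. We write $\langle\cdot,\cdot\rangle$ for $g$, and use the convention $R(a,b)=[\nabla_a,\nabla_b]-\nabla_{[a,b]}$.

### 2.1 Anosov magnetic flows

The flow preserves the Liouville measure and is ergodic for it. The bundles $\mathbb E^s$ and $\mathbb E^u$ consist of the vectors that tend to zero in forward and backward time, respectively. A vector whose images have norm at most $e^{o(|t|)}$ as $t\to\pm\infty$ is a multiple of $X$.

Let $\gamma$ be the trajectory with $\dot\gamma(0)=v$. We identify $T_vUM$ with the initial data $(J(0),J'(0))$, where $J'(0)\perp v$, of the solutions of

$$J''+R(J,\dot\gamma)\dot\gamma=(\nabla_JY)\dot\gamma+YJ'.\tag{2.1}$$

Since $d\sigma=0$, for any two solutions the quantity

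$$\Omega(J_1,J_2)=\langle J_1,J_2'\rangle-\langle J_1',J_2\rangle+\sigma(J_1,J_2)\tag{2.2}$$

is independent of $t$.

If $\sigma=0$, then $g$ has no conjugate points [Kl]. In that case $\mathbb E^s$ and $\mathbb E^u$ are the graphs $J'=U^sJ$ and $J'=U^uJ$ of symmetric operators on $v^\perp$, and by [Eb]

$$U^u-U^s\text{ is positive definite.}\tag{2.3}$$

**Theorem 2.1** ([BFL, BCG]). *If $\sigma=0$ and $\mathbb E^s,\mathbb E^u$ are $C^\infty$, then $g$ is locally symmetric of negative curvature.*

This is usually quoted for negatively curved $g$, so we recall why the Anosov property suffices. By [BFL], there is a closed $1$-form $\theta$ with $1+\theta(X)>0$ such that, up to finite covers, the flow of $X/(1+\theta(X))$ is smoothly conjugate to the geodesic flow of a closed locally symmetric space of negative curvature.

As $n\ge3$, we have $\pi_1(UM)=\pi_1(M)$. A closed geodesic and its reverse represent inverse classes, so they have equal periods in the symmetric model. Hence $\theta$ integrates to zero over every closed orbit, and so it is exact. The geodesic flow of $g$ is then itself smoothly conjugate to the model. The conjugacy rigidity theorem of [BCG], which makes no curvature assumption on $g$, shows that the two metrics are isometric.

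### 2.2 Leaves

Let $\mathbb F_k\to UM$ be the bundle of pairs $(v,\Pi)$, where $\Pi$ is an oriented tangent $k$-plane containing the unit vector $v$. It carries a smooth distribution $\mathcal D$ of rank $2k-1$, formed by the velocities of curves whose base point moves in the direction of $\Pi$ and along which $\Pi$ has zero covariant derivative. For an oriented leaf $N$, the map $v\mapsto(v,TN)$ makes $UN$ an integral manifold of $\mathcal D$. Let $Z_k\subseteq\mathbb F_k$ be the union of these integral manifolds.

**Lemma 2.2.** *The sets $Z_k$ and $\mathcal T$ are closed. So is the subset of $Z_2$ coming from leaves of constant curvature $-1$.*

*Proof.* Fix $r$ smaller than the injectivity radius. Call a set of $k$-planes *full* if, for each of its elements $\Pi$, the disc $\exp(\Pi\cap B_r)$ is totally magnetic and has all its tangent planes in the set. The tangent planes of the $k$-dimensional leaves form a full set. The discs depend smoothly on $\Pi$, so the closure of a full set is full. The discs of a full set patch together to complete leaves. This proves that $Z_k$ is closed, and the same argument applies with the curvature prescribed. Finally, $\mathcal T$ is the union of the projections of the compact sets $Z_k$. ∎

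Let $\nu$ be the normal bundle of a leaf $N$. For $v\in U_xN$, let $\mathcal N_v=\nu_x\oplus\nu_x\subseteq T_vUM$ be the space of normal initial data for (2.1).

**Lemma 2.3.** *The splitting $T_vUM=T_vUN\oplus\mathcal N_v$ is invariant under the flow. The space $\mathcal N_v$ is spanned by stable and unstable vectors, and $T_vUN$ is spanned by $X$ together with stable and unstable vectors.*

*Proof.* The first summand is invariant because $UN$ is. By (1.1), both $Y$ and $R(\cdot,v)v$ preserve $\nu$. The bundles $TN$ and $\nu$ are parallel along $N$, and $\sigma(TN,\nu)=0$. For $J\in\nu$ and $a\in TN$, closedness of $\sigma$ then gives

$$(\nabla_J\sigma)(v,a)=-(\nabla_v\sigma)(a,J)-(\nabla_a\sigma)(J,v)=0.$$

So (2.1) preserves normal fields. The two projections are thus bounded and commute with $d\varphi^t$, and therefore they preserve $\mathbb E^s$ and $\mathbb E^u$. ∎

### 2.3 The Brin group

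Following [MT], we transport frames along trajectories with the metric connection $D/dt-Y$. This defines the *magnetic frame flow* on the principal $\mathrm{SO}(n-1)$-bundle $PM\to UM$. It induces a flow $\Phi^t$ on $\mathbb F_k$ which is isometric on the fibers over $UM$. By (1.1), $\Phi^t$ preserves each $UN\subseteq Z_k$.

We use the following form of Brin's theorem [Br]; see [Le] and [CLMS, Proposition 3.2].

**Theorem 2.4.** *There are a closed subgroup $B\le\mathrm{SO}(n-1)$ and a smooth invariant principal $B$-subbundle $Q\subseteq PM$ on which the frame flow is ergodic for the natural smooth measure.*

## 3 Geometry of families of leaves

In this section we pass from a closed set of leaves to a smooth family, and study the deformations of one leaf inside that family.

### 3.1 Deformation spaces

**Lemma 3.1.** *Let $Z\subseteq Z_k$ be a closed $\Phi^t$-invariant set which projects onto $UM$. Then $Z$ contains a compact smooth invariant subbundle $\mathcal X\to UM$ on which $\Phi^t$ is ergodic for a smooth volume. Moreover, $\mathcal X$ is foliated by unit tangent bundles of leaves.*

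*Proof.* Write $\mathbb F_k=Q\times_B\mathrm{Gr}$, where $\mathrm{Gr}$ is the Grassmannian of oriented $(k-1)$-planes in $\mathbb R^{n-1}$. Each $B$-orbit $O\subseteq\mathrm{Gr}$ gives a smooth invariant ergodic subbundle $Q\times_BO$. Choose $q\in Q$ with dense orbit. The set $Z$ contains a point $[q,o]$, and hence contains its orbit closure $\mathcal X=Q\times_B(Bo)$.

The normal bundle of $\mathcal X$ in $\mathbb F_k$ is a quotient of the vertical bundle, so the flow acts on it isometrically. Thus a vector at a point of $\mathcal X$ which tends to zero in either time direction is tangent to $\mathcal X$. On $\mathcal D$, the norms coming from $\mathbb F_k$ and from $UM$ are comparable. Lemma 2.3 now shows that $\mathcal D$ is tangent to $\mathcal X$ at every point of $\mathcal X$. Since $\mathcal D$ is smooth and $\mathcal X$ is a closed submanifold, every $UN$ which meets $\mathcal X$ is contained in it. ∎

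Fix such a family $\mathcal X$. It is the full preimage of a submanifold $\overline{\mathcal X}$ of the bundle of oriented $k$-planes, and $\overline{\mathcal X}$ is foliated by leaves. Let $\mathcal V$ be the normal bundle of this foliation, pulled back to $\mathcal X$ when convenient. There is an embedding

$$\mathcal V_\Pi\subseteq\Pi^\perp\oplus\operatorname{Hom}(\Pi,\Pi^\perp),$$

which records the normal velocity of the base point and the covariant derivative of the plane.

A leaf $N$ of the family is simply connected, so linear holonomy trivializes $\mathcal V$ along $N$. Locally, a flat section is the derivative of a one-parameter family of leaves. As $N$ is totally geodesic, such a section equals $(\xi,\nabla\xi)$, where $\xi$ is the normal variation field. We call the space $V=V_N$ of these fields $\xi$ the *deformation space* of $N$. The map $\xi\mapsto(\xi(x),\nabla\xi(x))$ identifies $V$ with the fiber of $\mathcal V$ at any $x\in N$.

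In these terms, the derivative of $\Phi^t$ on $\mathcal V=T\mathcal X/\mathcal D$ is the identity of $V$. Only the norm changes along a trajectory $\gamma$, and we write $\|\xi\|_t^2=(|\xi|^2+|\nabla\xi|^2)(\gamma(t))$.

**Lemma 3.2.** *Let $v\in U_xN$.*

1. *The map $V\to\mathcal N_v$ given by $\xi\mapsto(\xi(x),\nabla_v\xi)$ is onto. Its kernel $V^0_v$ is identified, by $\xi\mapsto\nabla\xi(x)$, with the tangent space to the fiber of $\mathcal X\to UM$. On this kernel $\|\xi\|_t$ is constant.*
2. *Every $\xi\in V$ solves (2.1) along the magnetic trajectories of $N$, and the ordinary Jacobi equation along its geodesics.*
3. *For $a,b\in TN$, we have*
$$\nabla^2_{a,b}\xi=-R(\xi,a)b.\tag{3.1}$$

*Proof.* The map in (1) is the map $T\mathcal X/\mathcal D\to TUM/TUN$ induced by the submersion $\mathcal X\to UM$. Since $\Phi^t$ is isometric on fibers, (1) follows.

This map commutes with the flows, so Lemma 2.3 gives the first half of (2). The leaves are totally geodesic, so their geodesic flows also define a flow on $\mathcal X$, covering the geodesic flow of $g$. The same reasoning gives the second half.

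Polarizing the Jacobi equation gives $\nabla^2_{a,b}\xi+\nabla^2_{b,a}\xi=-R(\xi,a)b-R(\xi,b)a$. The Ricci and Bianchi identities give $\nabla^2_{a,b}\xi-\nabla^2_{b,a}\xi=R(\xi,b)a-R(\xi,a)b$. Adding the two yields (3.1). ∎

Call $v\in UN$ *regular* if there is a decomposition

$$V=\bigoplus_\lambda V_\lambda,\qquad\lim_{t\to\pm\infty}\tfrac1t\log\|\xi\|_t=\lambda\quad\text{for }0\ne\xi\in V_\lambda.\tag{3.2}$$

By the theorems of Oseledets and Fubini, there is a leaf $N$ for which almost every $v\in UN$ is regular and has a dense orbit in $UM$. We call such a leaf *typical*.

At a regular vector, Lemmas 2.3 and 3.2 show that $V_0=V_v^0$. They also show that $\bigoplus_{\lambda>0}V_\lambda$ and $\bigoplus_{\lambda<0}V_\lambda$ map isomorphically onto $\mathbb E^u\cap\mathcal N_v$ and $\mathbb E^s\cap\mathcal N_v$.

### 3.2 The Wronskian

For $\xi,\eta\in V$, define a $1$-form on $N$ by

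$$\omega(\xi,\eta)(a)=\langle\xi,\nabla_a\eta\rangle-\langle\nabla_a\xi,\eta\rangle,$$

and regard it also as a vector field. The next lemma is an instance of Noether's correspondence between linear first integrals and symmetries.

**Lemma 3.3.** *The field $K=\omega(\xi,\eta)$ is a Killing field of $N$ which preserves $\sigma|_N$. Along any trajectory $\gamma$,*

$$(|K|+|\nabla K|)(\gamma(t))\le C\|\xi\|_t\|\eta\|_t.\tag{3.3}$$

*Proof.* By Lemma 3.2(2), $\langle K,\dot c\rangle$ is constant along every geodesic $c$ of $N$, so $K$ is Killing. Put $f=\sigma(\xi,\eta)$. By (2.2), $\langle K,\dot\gamma\rangle+f$ is constant along every magnetic trajectory. Differentiating gives $\sigma(v,K)+df(v)=0$ for all $v\in UN$. Hence $\iota_K\sigma=df$ on $N$, and $K$ preserves $\sigma|_N$. The estimate follows from (3.1). ∎

*Proof of Theorem C.* The projection of some $Z_k$ contains a dense orbit, and so equals $UM$. Apply Lemma 3.1 to $Z_k$ and fix a typical leaf $N$. Let $G$ be the group of isometries of $N$ preserving $\sigma|_N$. It acts properly and isometrically on $UN$, and commutes with $\varphi^t$.

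We first claim that the orbit of a regular vector $v$ is an orbit of a one-parameter subgroup of $G$. Identify $\bigoplus_{\lambda\ne0}V_\lambda$ with $\mathcal N_v$. The form $\Omega$ of (2.2) is nondegenerate on this space. It is bounded and invariant, so it pairs $V_\lambda$ only with $V_{-\lambda}$.

Define $T\in\operatorname{End}(\mathcal N_v)$ by $\Omega(T\xi,\eta)=\sigma(\xi(x),\eta(x))$. The Lagrangian $\{\xi(x)=0\}$ lies in the kernel of $T$ and contains its image, so $T^2=0$. Therefore $I-T$ has nonzero trace, and one of its diagonal blocks for (3.2) is nonzero. This gives $\xi\in V_\lambda$ and $\eta\in V_{-\lambda}$ with

$$\omega(\xi,\eta)(v)=\Omega((I-T)\xi,\eta)=1.$$

Let $\widehat K$ be the lift of $K=\omega(\xi,\eta)$ to $UN$. By Lemma 3.3, the vector $d\varphi^t\widehat K(v)=\widehat K(\varphi^tv)$ has norm at most $e^{o(|t|)}$. Hence $\widehat K(v)$ is a multiple of $X(v)$, and the multiple is $\langle K,v\rangle=1$. So $\varphi^tv=\exp(tK)v$, as claimed.

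Next, let $h$ be a smooth $G$-invariant function on $UN$. The claim gives $Xh=0$ almost everywhere, so $h$ is invariant under the flow. For regular $v$, the norm of $dh$ is constant along the orbit of $v$. Thus $dh_v$ vanishes on stable and unstable vectors, and $dh_v=0$ by Lemma 2.3. It follows that $h$ is constant. Invariant smooth functions separate the orbits of a proper action, so $G$ is transitive on $UN$.

Thus $N$ is two-point homogeneous, and hence Euclidean or symmetric of rank one [Sz]. For $K'$ in the Lie algebra of $G$, the norm of $d\varphi^t\widehat{K'}(v)$ equals that of the lift of $\operatorname{Ad}(\exp(-tK))K'$ at $v$. If $N$ were Euclidean or compact, this would grow at most polynomially in $|t|$. The vectors $\widehat{K'}(v)$ span $T_vUN$, so this would contradict Lemma 2.3. Therefore $N$ has negative curvature.

A proper connected subgroup of $\operatorname{Isom}^0(N)$ fixes a point at infinity or preserves a proper totally geodesic submanifold, by the Karpelevich–Mostow theorem [Mo1]. It cannot be transitive on $UN$. So $G\supseteq\operatorname{Isom}^0(N)$, and $Y|_{TN}$ is parallel. Consequently, either $Y|_{TN}=0$, or $N$ is complex hyperbolic (possibly of complex dimension one) and $Y|_{TN}$ is $b\ne0$ times its complex structure. Recall that $UN$ has dense image in $UM$.

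In the second case, the identities

$$|Yv|=|b|,\qquad(\nabla_vY)v=0,\qquad\sec(v,Yv)=\text{a negative constant}$$

hold on $UN$, and hence on $UM$. The first makes $Y/b$ an orthogonal almost complex structure. The second makes $\nabla\sigma$ totally skew, so $\nabla\sigma=0$ because $d\sigma=0$. Thus $(M,g,Y/b)$ is Kähler, and the third identity says that it is complex hyperbolic.

In the first case, density gives $\sigma=0$. Rescale $g$ so that the minimum of the sectional curvature of $N$ is $-1$. Every vector of $UN$ is then tangent to a totally geodesic hyperbolic plane of curvature $-1$ in $N$. By Lemma 2.2, every vector of $UM$ is tangent to a leaf of this kind. ∎

## 4 Rigidity results

We now assume the hypotheses of Theorem D. Apply Lemma 3.1 to the set of two-dimensional leaves of curvature $-1$. The points of the resulting family $\mathcal X$ are orthonormal pairs $(v,w)$, and $\Phi^t$ is parallel transport along the geodesic $\gamma$ with $\dot\gamma(0)=v$. Our goal is a smooth invariant endomorphism of $\mathcal V$ which has different eigenvalues on the stable and unstable parts.

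### 4.1 Invariant operators

Let $\xi,\eta\in V$. The function $\kappa(t)=\omega(\xi,\eta)(w(t))$ is the normal component of a Killing field along a geodesic of the hyperbolic plane, so $\kappa''=\kappa$. Define smooth $2$-forms on $\mathcal V$ by

$$\Omega_0(\xi,\eta)=\omega(\xi,\eta)(v),\qquad\Omega_\pm(\xi,\eta)=\tfrac12\bigl(\kappa(0)\mp\kappa'(0)\bigr).$$

Along the flow, $\Omega_0$ is constant and $\Omega_\pm$ is multiplied by $e^{\mp t}$. Also $\Omega_++\Omega_-=\omega(\cdot,\cdot)(w)$. By Lemma 3.2(1),

$$\ker\omega(\cdot,\cdot)(v')=V^0_{v'}\quad\text{for every }v'\in UN.\tag{4.1}$$

Let $\mathcal V^0$ be the subbundle with fibers $V^0=V^0_v$.

**Lemma 4.1.** *The bundle $\mathcal V^0$ has a smooth invariant complement $\mathcal S$ in $\mathcal V$.*

*Proof.* Let $F\subseteq\nu$ be the tangent space at $w$ to the fiber of $\mathcal X$ over $v$. It is parallel along $\gamma$, and $\xi\mapsto\nabla_w\xi$ identifies $V^0$ with $F$. Every $w'$ in that fiber satisfies $R(w',v)v=-w'$ and $R(v,w')w'=-v$. Differentiating in a direction $u\in F$ gives

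$$R(u,v)v=-u,\qquad R(v,u)w+R(v,w)u=0.\tag{4.2}$$

For $u,u'\in F$, put $\alpha(u,u')=\langle R(v,u)w,u'\rangle$. By (4.2) this equals $\langle R(w,v)u,u'\rangle$, so it is skew. Hence $\langle R(u,w)v,u'\rangle=-\alpha(u',u)=\alpha(u,u')$ as well. The Bianchi identity now gives $3\alpha=0$.

By (3.1), $(\nabla_w\xi)'=-R(\xi,v)w$ along $\gamma$. So if $\xi|_\gamma$ takes values in $F$, then the $F$-component of $\nabla_w\xi$ is parallel. Together with (4.2), this shows that

$$C^\pm=\{\xi:\ \xi(x)\in F,\ \ \nabla_v\xi=\pm\xi(x),\ \ \nabla_w\xi\perp F\}$$

are smooth invariant subbundles. They map isomorphically onto the spaces of Jacobi fields $e^{\pm t}u$, with $u\in F$.

For $\xi\in V^0$ and $\eta\in C^-$, we compute $\Omega_+(\xi,\eta)=-\langle\nabla_w\xi,\eta(x)\rangle$. This is a perfect pairing. Therefore

$$C'=\{\xi:\ \xi(x)\perp F,\ \ \nabla_v\xi\perp F,\ \ \Omega_+(\xi,C^-)=0\}$$

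is a smooth invariant subbundle which maps isomorphically onto the normal Jacobi fields orthogonal to $F$. Take $\mathcal S=C^+\oplus C^-\oplus C'$. ∎

The bundle $\mathcal S$ is isomorphic to $\mathcal N$. So it has a continuous splitting $\mathcal S^u\oplus\mathcal S^s$ into unstable and stable parts, and at a regular vector its fiber is $\bigoplus_{\lambda\neq0}V_\lambda$.

Let $\pi_0$ be the projection onto $\mathcal V^0$ along $\mathcal S$, and let $\langle\cdot,\cdot\rangle_0$ be the invariant inner product on $\mathcal V^0$ from Lemma 3.2(1). The bilinear form

$$\widehat\Omega(\xi,\eta)=\Omega_0(\xi,\eta)+\langle\pi_0\xi,\pi_0\eta\rangle_0$$

is smooth, invariant and nondegenerate. Define smooth endomorphisms $\Theta_\pm$ of $\mathcal V$ by

$$\widehat\Omega(\Theta_\pm\xi,\eta)=\Omega_\pm(\xi,\eta).$$

Since $\Omega_0$ and $\Omega_\pm$ are skew,

$$\widehat\Omega(\Theta_\pm\xi,\eta)=\widehat\Omega(\xi,\Theta_\pm\eta)\quad\text{whenever }\xi\in\mathcal S.\tag{4.3}$$

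Let $\mathcal A=\bigoplus_j\mathcal A_j$ be the free unital real algebra on the symbols $\Theta_+,\Theta_-,\pi_0$, which are given the degrees $1,-1,0$. In a word of degree zero the factors $e^{\mp t}$ cancel. Hence

$$\text{every element of }\mathcal A_0\text{ defines a smooth flow-invariant endomorphism of }\mathcal V.\tag{4.4}$$

### 4.2 An action of $\mathrm{SL}_2(\mathbb R)$

Fix a typical leaf $N$ and a regular vector $v\in U_xN$. Let $D$ be the operator equal to $\lambda$ on $V_\lambda$.

The Killing fields of $N$ form the Lie algebra $\mathfrak g\cong\mathfrak{sl}_2(\mathbb R)$. It splits as $\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$, where $\mathfrak g_j$ consists of the fields growing like $e^{jt}$ along $\gamma$. This is the eigenspace decomposition of $\operatorname{ad}K_\gamma$, for an infinitesimal translation $K_\gamma$ along $\gamma$. The forms $\Omega_+,\Omega_0,\Omega_-$ are the components of $\omega$ in $\mathfrak g_{-1},\mathfrak g_0,\mathfrak g_1$, respectively.

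**Lemma 4.2.** *There is a representation of $\mathrm{SL}_2(\mathbb R)$ on $V$ for which $\omega\colon\Lambda^2V\to\mathfrak g$ is equivariant, and which has the following property. If $H$ is the operator corresponding to $K_\gamma$, then $\chi=D-H$ commutes with the representation, satisfies $\omega(\chi\xi,\eta)+\omega(\xi,\chi\eta)=0$, and*

$$V^0=\ker H\cap\ker\chi.$$

*Proof.* Consider the algebraic Lie algebra

$$\mathfrak h=\{(A,K)\in\mathfrak{gl}(V)\oplus\mathfrak g:\ \omega(A\xi,\eta)+\omega(\xi,A\eta)=[K,\omega(\xi,\eta)]\text{ for all }\xi,\eta\}.$$

Applying (3.3) in both time directions gives $\omega(V_\lambda,V_\mu)\subseteq\mathfrak g_{\lambda+\mu}$. So $(D,K_\gamma)\in\mathfrak h$. The same holds for almost every geodesic of $N$, and hence $\mathfrak h\to\mathfrak g$ is onto.

By [Mo2], the semisimple element $(D,K_\gamma)$ lies in a reductive subalgebra $\mathfrak r$ complementary to the unipotent radical of $\mathfrak h$. As $\mathfrak g$ is simple, $\mathfrak r$ still maps onto $\mathfrak g$. So $\mathfrak r$ is the direct sum of the kernel of this map and an ideal isomorphic to $\mathfrak g$. The ideal defines the representation, and $(\chi,0)$ lies in the kernel.

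By (4.1), an element of $\mathrm{SL}_2(\mathbb R)$ taking $v$ to $v'$ takes $V^0_v$ to $V^0_{v'}$. The rotation by $\pi$ about $x$ therefore preserves $V^0=\ker(H+\chi)$, while it conjugates $H+\chi$ to $-H+\chi$. Both operators vanish on $V^0$, which proves the last assertion. ∎

The operators $H$ and $\chi$ are simultaneously diagonalizable over $\mathbb R$. Let $V_{a,c}$ be the joint eigenspace on which $H=a\in\frac12\mathbb Z$ and $\chi=c$. Put

$$V'=\bigoplus_{a\in\mathbb Z}V_{a,0},\qquad V''=\bigoplus_{c\neq0\text{ or }a\notin\mathbb Z}V_{a,c}.$$

These are subrepresentations, $V^0=V_{0,0}\subseteq V'$, and $V''$ lies in $\mathcal S$. By equivariance, $\widehat\Omega$ pairs $V_{a,c}$ only with $V_{-a,-c}$, and $\Omega_\pm$ pairs it only with $V_{-a\mp1,-c}$. Thus

$$\omega(V',V'')=0,\qquad\Theta_\pm V_{a,c}\subseteq V_{a\pm1,c}.\tag{4.5}$$

In particular, $V'$ and $V''$ are $\mathcal A$-modules, graded by the eigenvalues of $D$. For the family of all planes in real hyperbolic space one has $V=V'$. For the family of complex lines in complex hyperbolic space one has $V=V''$.

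**Lemma 4.3.** *For each integer $j\ne0$, some element of $\mathcal A_0$ is invertible on $V_{j,0}$ and vanishes on every other $V_{a,c}$.*

*Proof.* By symmetry we may take $j>0$. We use $\Theta_+^j\pi_0\Theta_-^j$, which vanishes on the other joint eigenspaces by (4.5).

Let $e$ be the operator corresponding to a nonzero element of $\mathfrak g_1$. For some constant $c_0\ne0$, equivariance gives

$$\Omega_0(e\xi,\eta)+\Omega_0(\xi,e\eta)=c_0\,\Omega_+(\xi,\eta),\qquad\Omega_+(e\xi,\eta)+\Omega_+(\xi,e\eta)=0.$$

For $\xi\in V^0$ and $i\geq1$, induction yields $\Omega_0(e^i\xi,\cdot)=ic_0\,\Omega_+(e^{i-1}\xi,\cdot)$. So on $V^0$ the operator $\Theta_+^j$ is a nonzero multiple of $e^j$. Likewise, $\Theta_-^j$ is there a nonzero multiple of the $j$-th power of a lowering operator. By the representation theory of $\mathfrak{sl}_2$, the two maps $\Theta_\pm^j\colon V^0\to V_{\pm j,0}$ are onto and have the same kernel $I_j$.

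Let $T_j=\pi_0\Theta_-^j\Theta_+^j$, acting on $V^0$. By (4.3),

$$\langle T_j\xi,\eta\rangle_0=\Omega_0(\Theta_+^j\xi,\Theta_-^j\eta).$$

As $\Omega_0$ pairs $V_{j,0}$ perfectly with $V_{-j,0}$, the operator $T_j$ has kernel $I_j$ and image $I_j^\perp$. If $\Theta_+^j\pi_0\Theta_-^j$ kills $\Theta_+^j\xi$, then $T_j\xi\in I_j\cap I_j^\perp=0$. Hence $\xi\in I_j$ and $\Theta_+^j\xi=0$. ∎

### 4.3 A parity argument

The remaining summand $V''$ is controlled by the positivity in (2.3). For a graded subspace or subquotient $W$ of $V''$, write $W^u$ and $W^s$ for its parts of positive and negative degree.

**Lemma 4.4.** *Every graded $\mathcal A$-submodule $W$ of $V''$ satisfies $\dim W^u=\dim W^s$. Consequently, so does every graded subquotient.*

*Proof.* Let $\Theta=\Theta_++\Theta_-$, acting on the symplectic space $(V'',\Omega_0)$. It is self-adjoint by (4.3). It has no real eigenvalue. Indeed, if $\Theta\xi=r\xi$, then $\xi$ lies in the kernel of $\omega(\cdot,\cdot)(w-rv)$. By (4.1), this kernel is a rotated copy of $V^0$, so it is contained in $V'$.

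*A positive Lagrangian.* Let $L=\{\xi\in V:\xi(x)=0\}$ and $d=\dim V^0$. The space $L$ has dimension $(\dim V+d)/2$, and it is isotropic for both $\Omega_0$ and $\Omega_++\Omega_-$. It contains $V^0_{v'}$ for every $v'\in U_xN$.

The representation $V'$ is a sum of $d$ irreducible representations of odd dimension. Realize the one of dimension $2j+1$ on binary forms of degree $2j$. Its zero-weight vector is $(y_1y_2)^j$, whose rotations are the forms

$$\bigl(\cos\theta\,y_1y_2+\tfrac12\sin\theta\,(y_2^2-y_1^2)\bigr)^j.$$

These span a space of dimension $j+1$. Hence $\dim(L\cap V')\ge(\dim V'+d)/2$, so $L\cap V'$ is maximal isotropic in $(V',\Omega_0)$.

The $V'$-component of any element of $L$ is $\Omega_0$-orthogonal to $L\cap V'$, and so belongs to it. Therefore $L=(L\cap V')\oplus\ell$, where $\ell=L\cap V''$ is Lagrangian in $V''$. Since $\ell$ is also isotropic for $\Omega_++\Omega_-$, it is $\Theta$-invariant.

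For $\xi=\xi^u+\xi^s\in V''$, put $q(\xi)=\Omega_0(\xi^u,\xi^s)$. If $0\ne\xi\in\ell$, then $y=\xi^u(x)=-\xi^s(x)$ is nonzero, and (2.3) gives

$$q(\xi)=\langle(U^u-U^s)y,y\rangle>0.$$

*A negative Lagrangian.* By the definition of $V''$, we can choose $\tau\in\mathbb R$ such that $a+\tau c\notin\mathbb Z$ for every nonzero $V_{a,c}\subseteq V''$. Let $\varepsilon$ act on $V_{a,c}$ by the sign $(-1)^{\lfloor a+\tau c\rfloor}$.

This operator commutes with $D$, and it anticommutes with $\Theta$ by (4.5). It changes the sign of $\Omega_0$, because $\lfloor r\rfloor+\lfloor-r\rfloor=-1$ for $r\notin\mathbb Z$. So $\ell'=\varepsilon\ell$ is a $\Theta$-invariant Lagrangian on which $q$ is negative definite. In particular, $V''=\ell\oplus\ell'$.

*The signature.* Let $\rho$ equal $1$ on $\ell$ and $-1$ on $\ell'$, and put $\beta(\xi,\eta)=\Omega_0(\xi,\rho\eta)$. This form is symmetric, and $\Theta$ is self-adjoint for it. If $\zeta=\xi+\xi'$ with $\xi\in\ell$ and $\xi'\in\ell'$, then

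$$\beta(\zeta,\zeta)=-2\Omega_0(\xi,\xi')=-2\Omega_0(\xi^u,\xi'^s)-2\Omega_0(\xi^s,\xi'^u).$$

If $\zeta\neq0$ is unstable, then $\xi'^s=-\xi^s$, and this equals $2(q(\xi)-q(\xi'))>0$. If $\zeta\neq0$ is stable, then $\xi'^u=-\xi^u$, and it equals $-2(q(\xi)-q(\xi'))<0$. Thus $\beta|_W$ is nondegenerate, of signature $(\dim W^u,\dim W^s)$.

In $W\otimes\mathbb C$, take the sum of the generalized eigenspaces of $\Theta$ whose eigenvalues have positive imaginary part. It has half the dimension of $W\otimes\mathbb C$, and it is isotropic for the Hermitian extension of $\beta$. Hence the two indices of $\beta|_W$ are equal. ∎

The last step is the classical signature count for self-adjoint operators in indefinite inner product spaces. The decomposition $V'\oplus V''$ is modeled on the splitting of a pencil of skew forms into Kronecker and Jordan blocks.

**Lemma 4.5.** *There is $P\in\mathcal A_0$ whose only eigenvalue on $\bigoplus_{\lambda>0}V_\lambda$ is $1$, and whose only eigenvalue on $\bigoplus_{\lambda<0}V_\lambda$ is $0$.*

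*Proof.* It suffices to show that these two $\mathcal A_0$-modules have no composition factor in common. Indeed, the image of $\mathcal A_0$ in $\operatorname{End}(V)$, modulo its radical, is a product of simple algebras, and we may then take for $P$ a lift of a suitable central idempotent.

By Lemma 4.3, a composition factor of $V_{j,0}$, with $j\in\mathbb Z\setminus\{0\}$, occurs in no other joint eigenspace. It remains to consider $V''$. Take a composition series of $V''$ as a graded $\mathcal A$-module. Each factor $W$ is generated by any nonzero homogeneous element. So each nonzero $W_\lambda$ is a simple $\mathcal A_0$-module, and $W_{\lambda+j}=\mathcal A_jy$ for $0\ne y\in W_\lambda$.

Suppose that $W_\lambda\cong W'_\mu\neq0$ for two factors $W,W'$, with $\lambda>0>\mu$. Let $y\neq0$ and $y'$ correspond under this isomorphism. For $A\in\mathcal A_j$, simplicity gives

$$Ay=0\iff\mathcal A_{-j}Ay=0\iff\mathcal A_{-j}Ay'=0\iff Ay'=0.$$

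Hence $\dim W_{\lambda+j}=\dim W'_{\mu+j}$ for every $j\in\mathbb Z$, and in particular $\dim W=\dim W'$. Lemma 4.4 now yields

$$\tfrac12\dim W\ \ge\ \sum_{j\ge0}\dim W_{\lambda+j}\ =\ \sum_{j\ge0}\dim W'_{\mu+j}\ \ge\ \tfrac12\dim W'+\dim W'_\mu,$$

which is a contradiction. ∎

### 4.4 Proofs of the main results

*Proof of Theorem D.* By (4.4), the element $P$ of Lemma 4.5 defines a smooth flow-invariant endomorphism of $\mathcal V$ over all of $\mathcal X$. It preserves $\mathcal S^u$ and $\mathcal S^s$, since these consist of the vectors that tend to zero in backward and forward time.

The characteristic polynomials of $P$ on these two bundles are continuous invariant functions on $\mathcal X$. By ergodicity they are constant, and Lemma 4.5 computes them at one point. Thus, everywhere on $\mathcal X$,

$$\mathcal S^u=\ker\bigl((P-1)^{n-2}|_{\mathcal S}\bigr),\qquad\mathcal S^s=\ker\bigl(P^{n-2}|_{\mathcal S}\bigr).$$

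These are kernels of smooth bundle maps of constant rank, so they are smooth.

At $(v,w)\in\mathcal X$, the space $\mathbb E^u(v)$ is the direct sum of the image of $\mathcal S^u$ in $\mathcal N_v$ and the line spanned by the initial data $(w,w)$. So the pullback of $\mathbb E^u$ to $\mathcal X$ is smooth. Since $\mathcal X\to UM$ is a surjective submersion, $\mathbb E^u$ is smooth. The same argument, with $(w,-w)$, applies to $\mathbb E^s$. ∎

*Proof of Theorem A.* The set $\mathcal T$ is invariant, and it is closed by Lemma 2.2. By ergodicity, it either has measure zero, and is then nowhere dense, or equals $UM$. In the latter case we apply Theorem C. Its first alternative is the desired conclusion. Under its second alternative, Theorem D and Theorem 2.1 show that $g$ is locally symmetric of negative curvature. ∎

*Proof of Corollary B.* (1) Local symmetry follows from Theorem A. Every submanifold in question lies in a maximal one, and finitely many proper submanifolds cannot have dense unit tangent vectors. So there are infinitely many maximal closed totally geodesic submanifolds of dimension at least $2$. This implies arithmeticity in the real and complex hyperbolic cases [BFMS1, BFMS2]. In the quaternionic and Cayley cases every lattice is arithmetic [Cor, GS].

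(2) An open subset of $U_xM$ determines an open set of forward endpoints in $\partial\widetilde M$. Having a dense forward orbit depends only on the forward endpoint, and it holds for a dense set of vectors. So $\mathcal T$ contains a dense orbit, and Theorem A applies.

(3) In a closed hyperbolic manifold, the unit tangent bundles of infinitely many distinct maximal closed totally geodesic submanifolds of dimension at least $2$ have dense union. This is a standard consequence of the theorems of Ratner and Mozes–Shah [MS]; see also [BFMS1]. Thus the pairs of points which lie in the limit set of a common lift of one of our submanifolds are dense in $\partial\widetilde M\times\partial\widetilde M$.

The metrics $g$ and $g_0$ have the same boundary at infinity, and homotopic immersions have lifts with the same limit sets. A $g$-geodesic with both endpoints in the limit set of a totally geodesic lift lies in that lift. Hence $\mathcal T$ is dense for $g$. By Theorem A the metric $g$ is locally symmetric, and by Mostow rigidity it has constant curvature. ∎

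## References

[ABM] P. Albers, G. Benedetti, L. Maier, The Hopf–Rinow theorem and the Mañé critical value for magnetic geodesics on odd-dimensional spheres, 2025.

[BFMS1] U. Bader, D. Fisher, N. Miller, M. Stover, Arithmeticity, superrigidity, and totally geodesic submanifolds, *Ann. of Math.* 193 (2021).

[BFMS2] U. Bader, D. Fisher, N. Miller, M. Stover, Arithmeticity, superrigidity and totally geodesic submanifolds of complex hyperbolic manifolds, *Invent. Math.* 233 (2023).

[BFL] Y. Benoist, P. Foulon, F. Labourie, Flots d'Anosov à distributions stable et instable différentiables, *J. Amer. Math. Soc.* 5 (1992).

[BCG] G. Besson, G. Courtois, S. Gallot, Entropies et rigidités des espaces localement symétriques de courbure strictement négative, *Geom. Funct. Anal.* 5 (1995).

[Br] M. Brin, The topology of group extensions of C-systems, *Mat. Zametki* 18 (1975).

[BG] M. Brin, M. Gromov, On the ergodicity of frame flows, *Invent. Math.* 60 (1980).

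[CMN] D. Calegari, F. C. Marques, A. Neves, Counting minimal surfaces in negatively curved 3-manifolds, *Duke Math. J.* 171 (2022).

[CLMS] M. Cekić, T. Lefeuvre, A. Moroianu, U. Semmelmann, On the ergodicity of the frame flow on even-dimensional manifolds, *Invent. Math.* 238 (2024), arXiv:2111.14811.

[CNS] C. Connell, T. Nguyen, R. Spatzier, Hyperbolic rank rigidity for manifolds of 1/4-pinched negative curvature, *Ergodic Theory Dynam. Systems* 40 (2020).

[Con] D. Constantine, 2-frame flow dynamics and hyperbolic rank rigidity in nonpositive curvature, *J. Mod. Dyn.* 2 (2008).

[Cor] K. Corlette, Archimedean superrigidity and hyperbolic geometry, *Ann. of Math.* 135 (1992).

[Eb] P. Eberlein, When is a geodesic flow of Anosov type? I, *J. Differential Geom.* 8 (1973).

[FFL] S. Filip, D. Fisher, B. Lowe, Finiteness of totally geodesic hypersurfaces, arXiv:2408.03430.

[GS] M. Gromov, R. Schoen, Harmonic maps into singular spaces and p-adic superrigidity for lattices in groups of rank one, *Publ. Math. IHÉS* 76 (1992).

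[Ham] U. Hamenstädt, A geometric characterization of negatively curved locally symmetric spaces, *J. Differential Geom.* 34 (1991).

[Han] N. Hanson, Totally geodesic submanifolds in products of non-positively curved manifolds, arXiv:2604.01415.

[Ji] R. Jiang, Counting essential minimal surfaces in closed negatively curved n-manifolds, arXiv:2108.01796.

[Kl] W. Klingenberg, Riemannian manifolds with geodesic flow of Anosov type, *Ann. of Math.* 99 (1974).

[Le] T. Lefeuvre, Isometric extensions of Anosov flows via microlocal analysis, *Comm. Math. Phys.* 399 (2023), arXiv:2112.05979.

[LS] S. Lin, B. Schmidt, Manifolds with many hyperbolic planes, *Differential Geom. Appl.* 52 (2017).

[Lo] B. Lowe, Rigidity of totally geodesic hypersurfaces in negative curvature, arXiv:2306.01254.

[MT] J. Marshall Reber, I. Terek, Finiteness of totally magnetic hypersurfaces, *SIGMA* 22 (2026), 043, arXiv:2602.00439.

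[Mo1] G. D. Mostow, Some new decomposition theorems for semi-simple groups, *Mem. Amer. Math. Soc.* 14 (1955).

[Mo2] G. D. Mostow, Fully reducible subgroups of algebraic groups, *Amer. J. Math.* 78 (1956).

[MS] S. Mozes, N. Shah, On the space of ergodic invariant measures of unipotent flows, *Ergodic Theory Dynam. Systems* 15 (1995).

[Sz] Z. I. Szabó, A short topological proof for the symmetry of 2 point homogeneous spaces, *Invent. Math.* 106 (1991).
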